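\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\cod}{\operatorname{cod}}

\title{Dense Zarankiewicz and Diagonal Bipartite Ramsey Bounds Below $2^t$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for all large $t$, a bipartite graph with parts of size $N$ and
edge density at least $1/2$ contains $K_{t,t}$ as soon as
$N\ge 2^t\exp(-(\log t)^2/1000)$. The best earlier results, due to Mubayi and to
Person, require $N$ to be a constant multiple of $2^t$. It follows that the
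diagonal bipartite Ramsey number satisfies $b(t,t)\le 2^t\,t^{-\Omega(\log t)}$,
and in particular $b(t,t)=o(2^t)$. The same superpolynomial saving holds at
every fixed density and for every fixed number of colors.
\end{abstract}

\section{AI Declaration Statement}
The results, proofs and text of this paper were produced by an AI system that
was asked to improve the main theorem of~\cite{Mubayi}. They have not been
checked by a human referee or by a proof assistant.

\section{Introduction}\label{sec:introduction}

Write $z(m,n;s,t)$ for the largest number of edges in a subgraph of $K_{m,n}$ in
which no $s$ vertices of the first part have $t$ common neighbors.
K\H{o}v\'ari, S\'os, and Tur\'an~\cite{KST} proved that
\[
 z(N,N;t,t)\le (t-1)^{1/t}N^{2-1/t}+(t-1)N .
\]
At density $1/2$, their argument produces a $K_{t,t}$ once $N$ has order
$t2^t$. Mubayi~\cite{Mubayi} recently showed that $N\ge2^{t+81}$ suffices, and
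Person~\cite{Person} independently showed that $N\ge128\cdot2^t$ suffices. The
scale $2^t$ is a natural stopping point for all of these arguments, since below
it the average number of common neighbors of $t$ vertices can be less than one.
We pass this scale by a factor larger than any power of $t$. Logarithms without
a subscript are natural.

\begin{theorem}\label{thm:half}
Let $t$ be sufficiently large. If $G\subseteq K_{N,N}$ has at least $N^2/2$
edges and
\[
 N\ge 2^t\exp\!\left(-\frac{(\log t)^2}{1000}\right),
\]
then $G$ contains $K_{t,t}$.
\end{theorem}

In other words, density $1/2$ forces a $K_{t,t}$ with
$t\ge\log_2N+\Omega((\log\log N)^2)$, where the earlier results give
$t\ge\log_2N-O(1)$. We made no attempt to find the best constant in place of
$1/1000$. For other densities $\rho$, the known sufficient conditions are
$N\ge2^{41}[\rho(1-\rho)]^{-20}\rho^{-t}$~\cite{Mubayi} and, when $\rho\le1/2$,
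$N\ge128\rho^{-t}$~\cite{Person}. Our saving holds uniformly for densities that
are not too close to $0$ or $1$.

\begin{theorem}\label{thm:density}
There are absolute constants $\varepsilon>0$ and $t_0$ with the following
property. Let $t\ge t_0$ and $\rho(1-\rho)\ge t^{-\varepsilon}$. If
$G\subseteq K_{N,N}$ has at least $\rho N^2$ edges and
$N\ge\rho^{-t}\exp(-(\log t)^2/1000)$, then $G$ contains $K_{t,t}$.
\end{theorem}

Let $b_r(t)$ be the smallest $N$ for which every $r$-coloring of the edges of
$K_{N,N}$ has a monochromatic $K_{t,t}$, and write $b(t,t)=b_2(t)$. The study of
these numbers goes back to Beineke and Schwenk~\cite{BeinekeSchwenk}. The upper
bounds of Irving~\cite{Irving} and Thomason~\cite{Thomason} on $b(t,t)$ have
order $t2^t$. Conlon~\cite{Conlon}, building on work of
F\"uredi~\cite{Furedi}, proved
\[
 b(t,t)\le(2+o(1))2^t\log_2t .
\]
The theorems of Mubayi and Person give $b(t,t)=O(2^t)$, and Person's bound
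$b_r(t)\le128\,r^t$ is the best that we know of. In the other direction,
Hattingh and Henning~\cite{HattinghHenning} proved
$b(t,t)\ge(\sqrt2/e+o(1))\,t\,2^{t/2}$. Applying Theorem~\ref{thm:density} to
the most frequent color gives the following.

\begin{corollary}\label{thm:ramsey}
For all sufficiently large $t$,
\[
 b(t,t)\le\left\lceil 2^t\exp\bigl(-(\log t)^2/1000\bigr)\right\rceil .
\]
More generally, $b_r(t)\le\lceil r^t\exp(-(\log t)^2/1000)\rceil$ for
$2\le r\le t^{\varepsilon}/2$.
\end{corollary}

The saving has the same form as the one Sah~\cite{Sah} obtained for ordinary
diagonal Ramsey numbers, although the arguments are different. One would like
to replace $2^t$ in Theorem~\ref{thm:half} by $(2-c)^t$ for some $c>0$, and
ultimately by $2^{(1/2+o(1))t}$. We do not achieve this. Our results also say
nothing new about $z(N,N;t,t)$ for fixed $t$.

Section~\ref{sec:ideas} describes the method and states the main technical
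result, the one-step trading theorem (Theorem~\ref{thm:one-step}).
Sections~\ref{sec:regular}--\ref{sec:moment} contain the estimates behind it.
In Section~\ref{sec:proof} we prove that theorem and deduce the results above.

\section{Proof ideas}\label{sec:ideas}

We call the vertices of one class \emph{rows} and those of the other
\emph{columns}. A \emph{conflict} of a column with a set of rows is a row of the
set that is not adjacent to the column. Sections~\ref{sec:trade}--\ref{sec:compare}
are informal, and no proof depends on them. In them we take $\rho=1/2$ and
$N=2^te^{-\sigma}$, where $\sigma$ is a small multiple of $(\log t)^2$.

\subsection{Trading rows for columns}\label{sec:trade}

If columns are chosen one at a time, each choice halves the set of common
neighbors. That set has polynomial size while we still lack about $\sigma$
columns, up to a constant factor. At this point we keep a set $X$ of $t+D$ of
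the remaining rows, with $D$ about $t^{1/6}$. We should not expect any new column
to be adjacent to all of $X$. In a random graph, however, the expected number of
columns with exactly $c$ conflicts is
\[
 \binom{t+D}{c}2^{-D}e^{-\sigma},
\]
and this is large once $c$ is a suitable constant multiple of $D/\log t$. We
select such a column and discard its conflicts. This \emph{trade} gains one
column and multiplies the excess $D$ by $1-O(1/\log t)$. Hence we can make
$\Omega((\log t)^2)$ trades before $D$ falls to $t^{1/100}$, and these supply the
missing columns. The task is to show that trades are available in an arbitrary
$K_{t,t}$-free graph.

\subsection{The cost of planting columns}

The sets $X$ that arise are very unusual, since they have many common
neighbors. We handle this by fixing most of the columns at the outset, as
in~\cite{Conlon,Person}. Their common neighborhood $P$ is large enough for about
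$2q$ more columns, where $q$ has order $t^{1/5}$. We choose those columns at
random, as in dependent random choice~\cite{FoxSudakov}, and sample $X$ from
their common neighborhood. Compared with a uniform sample from $P$, this
multiplies probabilities by at most about $2^{2qD}$. Such changes of measure are
familiar from the planting method~\cite{AchlioptasCojaOghlan}.

It is therefore enough to show that a uniform sample from $P$ allows a trade
with failure probability well below $2^{-2qD}$. We use a $q$th moment. Each of
its $q$ factors must then contribute a saving that is exponential in $D$.

\subsection{Comparing two counts}\label{sec:compare}

In a general graph the number of columns with few conflicts need not be so
sharply concentrated. We instead compare it with the number of common neighbors
of $X$ after $4D$ random rows have been deleted. The planted columns force the
latter number to be large.

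The comparison is made by polynomials, in the spirit of approximate
inclusion--exclusion~\cite{LinialNisan}. Every multilinear polynomial $F$ will
assign to each column $y$ a weight $F[y,X]$, which vanishes if $y$ has more than
$\deg F$ conflicts. The variables stand for the odds of a conflict. They are
scaled so that the value $1$ corresponds to a column of density $\rho$ and the
value $0$ to a column of density one. When $K_{t,t}$ is forbidden, only columns
close to these two types matter.

The common-neighbor count above corresponds to a polynomial $\Pi$ of degree $4D$.
We construct a polynomial $Q$ of degree $O(D/\log t)$ such that $\Psi=\Pi-Q$ is
tiny near both $(0,\dots,0)$ and $(1,\dots,1)$. In suitable norms,
\begin{equation}\label{eq:ideas-poly}
 \|Q\|_0,\ \|\Psi\|_0,\ \|\Psi\|_1\le\rho^{(4-o(1))D}.
\end{equation}
From this we deduce, for a uniform sample $X$,
\begin{equation}\label{eq:ideas-moment}
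 \E\Bigl(\sum_y\Psi[y,X]\Bigr)^q\le\rho^{(4-o(1))Dq}.
\end{equation}
So the total $Q$-weight of the columns is close to their total $\Pi$-weight,
which is at least about $\rho^D$. Many columns must then have nonzero
$Q$-weight, and each of these has few conflicts.

\subsection{The one-step trading theorem}\label{sec:setup}

We now fix the setting for the rest of the paper. If Theorem~\ref{thm:density}
is false, then it has a sequence of counterexamples with $t\to\infty$ and
$\rho(1-\rho)\ge t^{-o(1)}$. All asymptotic notation refers to this sequence, and
all inequalities are asserted for sufficiently large $t$. Put
\begin{equation}\label{eq:parameters}
\begin{gathered}
 \kappa=\log(1/\rho),\qquad \sigma=\frac{(\log t)^2}{1000},\qquad
 \eta=t^{-1/6},\qquad D_0=\lfloor t^{1/6}\rfloor,\\
 q=2\lfloor t^{1/5}\rfloor,\qquad h=\lceil2\sigma/\kappa\rceil,\qquad k=2q+h.
\end{gathered}
\end{equation}
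Since $\kappa\ge1-\rho$, each of $1/\rho$, $1/(1-\rho)$, $1/\kappa$ and $h$ is at
most $t^{o(1)}$. Also $\kappa=o(\log t)$. An integer $D$ is \emph{admissible} if
$t^{1/100}\le D\le D_0$. For such $D$ we have $\kappa D\ge t^{1/100-o(1)}$, so
\begin{equation}\label{eq:absorb}
 e^{\sigma}t^{O(1)}=\rho^{-o(D)}.
\end{equation}
All error terms are uniform over admissible $D$.

In Section~\ref{sec:deduction} we extract from a counterexample a bipartite graph
$H$, with row set $P$ and column set $R$, that has the following properties.
\begin{enumerate}
\item[(H1)] Any $t$ distinct rows have fewer than $k$ common neighbors.
\item[(H2)] $\frac12e^{-\sigma}\rho^{-t}\le|R|\le\rho^{-t}$.
\item[(H3)] $|P|\ge t^{-2}e^{-\sigma}\rho^{-k}$.
\item[(H4)] Every row has at least $(1-2/t)\rho|R|$ neighbors.
\end{enumerate}
For $Y\subseteq R$, let $\Gamma(Y)$ be the set of rows adjacent to all of $Y$, and
put $\phi(Y)=|\Gamma(Y)|/|P|$. Thus $\phi(\emptyset)=1$. The \emph{density} of a
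column on a nonempty set $W$ of rows is the proportion of $W$ adjacent to it.
For a sequence $X$ of rows, $\cod(X)$ denotes the number of columns adjacent to
all of its entries. By (H3) and the choice of $h$,
\begin{equation}\label{eq:pool}
 \rho^{2q}|P|\ge t^{-2}e^{\sigma}\ge2t^4 .
\end{equation}

\begin{theorem}[One-step trading theorem]\label{thm:one-step}
Suppose that $H$ satisfies \textup{(H1)--(H4)}. Then there are a set $Y_0$ of
$2q$ columns and a set $X_0\subseteq\Gamma(Y_0)$ of $t+D_0$ rows with the
following property. For every admissible $D$ and every $X\subseteq X_0$ of size
$t+D$, at least $k$ columns have at most $73\kappa D/\log t$ conflicts with $X$.
\end{theorem}

Applying this theorem $h$ times will contradict (H1). Throughout
Sections~\ref{sec:regular}--\ref{sec:moment}, the graph $H$ satisfies
(H1)--(H4).

\section{Regular sets of columns}\label{sec:regular}

This section shows that only two types of column matter. A set $Y\subseteq R$ with
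$|Y|\le q$ is \emph{regular} if
\begin{enumerate}
\item[(R1)] $\phi(Y)\ge((1-\eta)\rho)^{|J|}\phi(Y\setminus J)$ for every
$J\subseteq Y$, and
\item[(R2)] for every $y\in Y$, the ratio $\phi(Y)/\phi(Y\setminus\{y\})$ is either
at most $(1+3\eta)\rho$ or at least $1-\eta$.
\end{enumerate}
Otherwise $Y$ is \emph{irregular}. Since $1-\eta\ge\rho$, condition (R1) with
$J=Y$ gives
\begin{equation}\label{eq:regular-large}
 \phi(Y)\ge((1-\eta)\rho)^{|Y|}\ge\rho^{2q}.
\end{equation}
In particular, the ratios in (R2) are defined whenever (R1) holds. Put
$\nu=\lceil t^{2/5}\rceil$.

\begin{lemma}\label{lem:regular}
With both sums restricted to sets $Y\subseteq R$ of size at most $q$,
\begin{align}
 \sum_{Y:\ \phi(Y)\ge\rho^{2q}}\phi(Y)^t&\le2k^q,\label{eq:total}\\
 \sum_{Y\text{ irregular}}\phi(Y)^{t-\nu}&\le\exp(-t^{5/6}/2).\label{eq:irregular}
\end{align}
\end{lemma}

\begin{proof}
Choose $X\in P^t$ uniformly. If $\phi(Y)\ge\rho^{2q}$, then $|\Gamma(Y)|\ge t^4$ by
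\eqref{eq:pool}. Conditioned on lying in $\Gamma(Y)$, the entries of $X$ are then
distinct with probability at least $1/2$. Hence
\[
 \phi(Y)^t\le2\Pr\bigl(\text{the entries of $X$ are distinct and lie in }\Gamma(Y)\bigr).
\]
By (H1), any one sequence $X$ belongs to the event on the right for at most
$\sum_{j\le q}\binom{k-1}j\le k^q$ sets $Y$. This proves \eqref{eq:total}.

Let $\Sigma$ be the sum of $\phi(Y)^{t-\nu}$ over all sets of size at most $q$. By
\eqref{eq:total}, the sets with $\phi(Y)\ge\rho^{|Y|}$ contribute at most
$2k^q\rho^{-q\nu}$. By (H2), the other sets contribute at most
$\sum_{j\le q}(|R|\rho^{t-\nu})^j\le(q+1)\rho^{-q\nu}$. Therefore
\begin{equation}\label{eq:Sigma}
 \Sigma\le\exp(t^{3/5+o(1)}).
\end{equation}

If (R1) fails, then it fails for a nonempty set $J$. Summing first over $J$ and
then over $Y\setminus J$, we see that such sets $Y$ contribute to
\eqref{eq:irregular} at most
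\begin{equation}\label{eq:R1fails}
 \Sigma\sum_{j=1}^q\Bigl(|R|\,((1-\eta)\rho)^{t-\nu}\Bigr)^j
 \le\Sigma\sum_{j=1}^q\Bigl(\rho^{-\nu}e^{-\eta(t-\nu)}\Bigr)^j
 \le\exp\bigl(-(1-o(1))t^{5/6}\bigr).
\end{equation}

Now suppose that (R1) holds and (R2) fails at $y$. Put $Y'=Y\setminus\{y\}$. Then
$|Y'|<q$ and $\phi(Y')\ge((1-\eta)\rho)^{|Y'|+1}$. We claim that, for any set $Y'$
with these two properties, fewer than $t$ columns outside $Y'$ have density
greater than $(1+3\eta)\rho$ on $\Gamma(Y')$. Otherwise apply
Lemma~\ref{lem:average} to $t$ such columns with $j=k-|Y'|$. Here $q\le j\le k$
and $k/t\le\eta\rho$. Using (H3), we obtain $j$ columns whose common neighborhood
in $\Gamma(Y')$ has size at least
\[
 \phi(Y')|P|\,((1+2\eta)\rho)^j
 \ge t^{-2}e^{-\sigma}\rho\,\bigl((1-\eta)(1+2\eta)\bigr)^q
 \ge t^{-2}e^{-\sigma}\rho\,e^{\eta q/2}\ge t,
\]
because $\eta q\ge t^{1/30}$. Together with $Y'$, these columns contradict (H1).
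This proves the claim.

Thus there are fewer than $t$ choices of $y$ for each $Y'$, and each has
$\phi(Y)<(1-\eta)\phi(Y')$. The sets in this last case contribute at most
$t(1-\eta)^{t-\nu}\Sigma\le\exp(-(1-o(1))t^{5/6})$. Adding this to
\eqref{eq:R1fails} proves \eqref{eq:irregular}.
\end{proof}

\section{The comparison polynomial: Proof of (\ref{eq:ideas-poly})}\label{sec:poly}

In this section and the next, fix an admissible $D$ and put
\[
\begin{gathered}
 m=t+D,\qquad n=4D,\qquad c=\left\lceil\frac{24\kappa D}{\log t}\right\rceil,\qquad
 a=n+2c,\qquad \ell=\lfloor t/a\rfloor,\\
 \zeta=\frac{1-\rho}{\rho},\qquad \gamma=\frac{5\eta}{1-\rho}=t^{-1/6+o(1)}.
\end{gathered}
\]
Since $\kappa D/\log t\to\infty$ and $\kappa=o(\log t)$, we have $c=o(D)$ and
\begin{equation}\label{eq:sizes}
 3c\le\frac{73\kappa D}{\log t},\qquad \frac nc\le t^{o(1)},\qquad
 a\le5t^{1/6},\qquad \ell\ge\frac{t^{5/6}}6 .
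\end{equation}
Moreover $c\log t=(24+o(1))\kappa D$, which gives
\begin{equation}\label{eq:convert}
 t^{-c/6+o(c)}=\rho^{(4+o(1))D}.
\end{equation}

\subsection{Two norms and an approximation}

Let $F$ be a real multilinear polynomial in $u_1,\dots,u_a$. For $w\in\{0,1\}$,
expand $F$ about $(w,\dots,w)$ and define
\begin{equation}\label{eq:norm}
 F=\sum_{I\subseteq[a]}f_{I,w}\prod_{i\in I}(u_i-w),\qquad
 \|F\|_w=\sum_{I\subseteq[a]}|f_{I,w}|\gamma^{|I|}.
\end{equation}
These are norms, and $\|FF'\|_w=\|F\|_w\|F'\|_w$ when $F$ and $F'$ involve disjoint
sets of variables. Note that $\|u_i-w\|_w=\gamma$ and
$\|u_i-(1-w)\|_w=1+\gamma\le2$.

With $K=\{n+1,\dots,n+2c\}$, define
\begin{align*}
 \Pi&=\prod_{i=1}^n\bigl(\rho+(1-\rho)u_i\bigr)
     =\sum_{I\subseteq[n]}(1-\rho)^{|I|}\prod_{i\in I}(u_i-1),\\
 \Pi'&=\sum_{I\subseteq[n],\ |I|<c}(1-\rho)^{|I|}\prod_{i\in I}(u_i-1),\\
 V&=\sum_{I\subseteq K,\ |I|\ge c}\ \prod_{i\in I}u_i\prod_{i\in K\setminus I}(1-u_i).
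\end{align*}
Thus $\Pi'$ is a Taylor polynomial of $\Pi$ at $(1,\dots,1)$, and $V$ is the usual
majority polynomial. Set
\[
 Q=\Pi'V,\qquad \Psi=\Pi-Q .
\]
Both are multilinear, and $\deg Q<3c$.

\begin{lemma}\label{lem:poly}
Each of $\|Q\|_0$, $\|\Psi\|_0$ and $\|\Psi\|_1$ is at most $\rho^{(4-o(1))D}$.
\end{lemma}

\begin{proof}
For either value of $w$, \eqref{eq:sizes} gives
\[
 \|\Pi'\|_w\le\sum_{j<c}\binom nj2^j\le(2en/c)^c=t^{o(c)} .
\]
The sum defining $V$ has at most $4^c$ terms, each with at least $c$ factors
$u_i$. Hence $\|V\|_0\le4^c\gamma^c2^c$. The polynomial $1-V$ is the corresponding
sum over $|I|<c$, in which each term has more than $c$ factors $1-u_i$. So
\[
 \|V\|_0,\ \|1-V\|_1\le(8\gamma)^c=t^{-c/6+o(c)}.
\]
Next,
\[
 \|\Pi-\Pi'\|_1\le\sum_{j\ge c}\binom nj\gamma^j
 \le\sum_{j\ge c}(en\gamma/c)^j\le t^{-c/6+o(c)} .
\]
Finally, since $\eta/\rho=o(\kappa)$,
\[
 \|\Pi\|_0=(\rho+5\eta)^{4D}\le\rho^{4D}e^{20D\eta/\rho}=\rho^{(4-o(1))D}.
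\]
The lemma now follows from \eqref{eq:convert} and
\[
 \|Q\|_0=\|\Pi'\|_0\|V\|_0,\qquad
 \|\Psi\|_0\le\|\Pi\|_0+\|Q\|_0,\qquad
 \|\Psi\|_1\le\|\Pi-\Pi'\|_1+\|\Pi'\|_1\|1-V\|_1.\qedhere
\]
\end{proof}

\subsection{From polynomials to weights}

Fix disjoint \emph{blocks} $B_1,\dots,B_a\subseteq[m]$ of size $\ell$, and let
$B_0$ consist of the remaining elements of $[m]$. For a sequence
$X=(x_1,\dots,x_m)\in P^m$, a conflict of a column $y$ is an index $j$ such that
$x_j$ is not adjacent to $y$. Given a multilinear polynomial
$F=\sum_If_I\prod_{i\in I}u_i$, put
\[
 F[y,X]=f_I\,(\ell\zeta)^{-|I|}
\]
if $y$ has exactly one conflict in each block $B_i$ with $i\in I$ and has no other
conflicts. If there is no such set $I\subseteq[a]$, put $F[y,X]=0$. This weight is
linear in $F$. Since $1/(\ell\zeta)\le\gamma$,
\begin{equation}\label{eq:pointwise}
 |F[y,X]|\le\|F\|_0,\qquad\text{and}\qquad
 F[y,X]=0\ \text{ if $y$ has more than $\deg F$ conflicts.}
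\end{equation}

Let $X^-$ be obtained from $X$ by deleting one uniformly chosen entry from each
of $B_1,\dots,B_n$, independently. For $I\subseteq[n]$, the coefficient of
$\prod_{i\in I}u_i$ in $\Pi$ is $\rho^n\zeta^{|I|}$, so the corresponding weight is
$\rho^n\ell^{-|I|}$. It follows that $\Pi[y,X]$ is $\rho^n$ times the probability
that all conflicts of $y$ are deleted. Hence, for each fixed $X$,
\begin{equation}\label{eq:probe}
 \sum_{y\in R}\Pi[y,X]=\rho^n\,\E\cod(X^-).
\end{equation}

\section{The moment estimate: Proof of (\ref{eq:ideas-moment})}\label{sec:moment}

For $X\in P^m$, define
\[
 S_D(X)=\sum_{y\in R}\Psi[y,X].
\]

\begin{lemma}\label{lem:moment}
If $X\in P^m$ is uniformly random, then $\E\,S_D(X)^q\le\rho^{(4-o(1))Dq}$.
\end{lemma}

Expanding the power gives a sum over sequences $(y_1,\dots,y_q)$ of columns, with
repetitions allowed. In the next two subsections we fix one such sequence whose
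underlying set $Y$ is regular. For $s\in[q]$, put
\[
 Y_s=\{y_{s'}:s'\ne s\},\qquad d_s=\frac{\phi(Y)}{\phi(Y_s)},\qquad
 v_s=\frac{1-d_s}{\zeta d_s}.
\]
If $y_s$ is repeated, then $d_s=1$. Otherwise (R1) and (R2) apply to $y_s$. In
either case, $d_s\ge1-\eta$ or $(1-\eta)\rho\le d_s\le(1+3\eta)\rho$. Set $w_s=0$
in the first situation and $w_s=1$ in the second. Using
$v_s-1=(\rho-d_s)/((1-\rho)d_s)$ when $w_s=1$, we get
\begin{equation}\label{eq:twotypes}
 |v_s-w_s|\le\frac{4\eta}{1-\rho}.
\end{equation}

\subsection{A single block}

For $g(u)=\alpha+\beta u$ and $X'\in P^\ell$, let $g[y,X']$ be $\alpha$ if $y$ has
no conflict with $X'$, let it be $\beta/(\ell\zeta)$ if $y$ has exactly one
conflict, and let it be zero otherwise. Put $\xi=t^{-1/4}$.

\begin{lemma}\label{lem:block}
Let $g_s(u)=\alpha_s+\beta_su$ with $|\alpha_s|,|\beta_s|\le1$ for $s\in[q]$. If
$X'\in P^\ell$ is uniformly random, then
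\[
 \Bigl|\E\prod_{s=1}^qg_s[y_s,X']\Bigr|\le\phi(Y)^\ell\prod_{s=1}^q\bigl(|g_s(v_s)|+\xi\bigr).
\]
\end{lemma}

\begin{proof}
Write $X'=(x_1,\dots,x_\ell)$, and choose $j_1,\dots,j_q\in[\ell]$ uniformly and
independently. For $j\ne j_s$, let $\chi_{s,j}(x)$ be the indicator that the row
$x$ is adjacent to $y_s$. For $j=j_s$, let $\chi_{s,j}(x)$ be $\alpha_s$ if $x$ is
adjacent to $y_s$ and $\beta_s/\zeta$ otherwise. Checking the cases of zero, one,
and several conflicts shows that
\[
 g_s[y_s,X']=\E_{j_s}\prod_{j=1}^\ell\chi_{s,j}(x_j).
\]
For fixed $j_1,\dots,j_q$, the expectation over $X'$ of the product of these $q$
products is
\[
 \prod_{j=1}^\ell\ \E_{x\in P}\prod_{s=1}^q\chi_{s,j}(x).
\]
We estimate the $j$th factor in terms of $A_j=\{s:j_s=j\}$. If $A_j$ is empty, the
factor is $\phi(Y)$. If $A_j=\{s\}$, it is
\[
 \alpha_s\phi(Y)+\frac{\beta_s}{\zeta}\bigl(\phi(Y_s)-\phi(Y)\bigr)=\phi(Y)\,g_s(v_s).
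\]
Suppose that $|A_j|\ge2$. We have $\max\{1,1/\zeta\}\le1/(1-\rho)$, and the set
$\{y_s:s\notin A_j\}$ omits at most $|A_j|$ elements of $Y$. By (R1), the factor
has absolute value at most
\[
 (1-\rho)^{-|A_j|}\,\phi(\{y_s:s\notin A_j\})\le\phi(Y)\,C^{|A_j|},
 \qquad\text{where } C=\frac2{\rho(1-\rho)}.
\]
Let $A$ be the union of the sets $A_j$ of size at least two. By
Lemma~\ref{lem:collision}, any given value of $A$ has probability at most
$(2\sqrt{q/\ell})^{|A|}$. Averaging over $j_1,\dots,j_q$ gives the upper bound
\[
 \phi(Y)^\ell\sum_{A\subseteq[q]}\bigl(2C\sqrt{q/\ell}\bigr)^{|A|}\prod_{s\notin A}|g_s(v_s)|
 =\phi(Y)^\ell\prod_{s=1}^q\bigl(|g_s(v_s)|+2C\sqrt{q/\ell}\bigr).
\]
By \eqref{eq:sizes}, $2C\sqrt{q/\ell}\le t^{-19/60+o(1)}\le\xi$.
\end{proof}

\subsection{All blocks together}

\begin{lemma}\label{lem:allblocks}
For every multilinear polynomial $F$ and uniformly random $X\in P^m$,
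\[
 \Bigl|\E\prod_{s=1}^qF[y_s,X]\Bigr|\le\phi(Y)^m\prod_{s=1}^q\bigl(2\|F\|_{w_s}\bigr).
\]
\end{lemma}

\begin{proof}
In the $s$th factor, expand $F$ about $(w_s,\dots,w_s)$ as in \eqref{eq:norm}.
Consider the term indexed by $I_1,\dots,I_q$, without its coefficient. Its $s$th
polynomial is $\prod_{i=1}^ag_{s,i}(u_i)$, where $g_{s,i}(u)=u-w_s$ for
$i\in I_s$ and $g_{s,i}=1$ otherwise. The weight of $y_s$ under this polynomial is
\[
 \mathbf 1[\,y_s\text{ has no conflict in }B_0\,]\prod_{i=1}^ag_{s,i}[y_s,X_{B_i}],
\]
where $X_{B_i}$ is the part of $X$ indexed by $B_i$. Different blocks are
independent. The set $B_0$ contributes $\phi(Y)^{|B_0|}$, and
Lemma~\ref{lem:block} applies to each of $B_1,\dots,B_a$. By \eqref{eq:twotypes}
and $\xi\le\eta$, the quantity $|g_{s,i}(v_s)|+\xi$ is at most $\gamma$ for
$i\in I_s$, and it equals $1+\xi$ for $i\notin I_s$. Since $a\xi=o(1)$, we have
$(1+\xi)^a\le2$. The expectation of this term therefore has absolute value at most
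$\phi(Y)^m\prod_s(2\gamma^{|I_s|})$. Multiply by $\prod_s|f_{I_s,w_s}|$ and sum
over $I_1,\dots,I_q$.
\end{proof}

\subsection{Completing the proof of Lemma~\ref{lem:moment}}

\begin{proof}[Proof of Lemma~\ref{lem:moment}]
Put $\delta=\max\{\|\Psi\|_0,\|\Psi\|_1\}$, so that $\delta\le\rho^{(4-o(1))D}\le1$
by Lemma~\ref{lem:poly}. We have
\[
 \E\,S_D(X)^q=\sum_{(y_1,\dots,y_q)\in R^q}\E\prod_{s=1}^q\Psi[y_s,X].
\]
If the underlying set $Y$ of a sequence is regular, then its term is at most
$\phi(Y)^t(2\delta)^q$ by Lemma~\ref{lem:allblocks} and $m\ge t$.

Suppose that $Y$ is irregular. By \eqref{eq:pointwise}, the product has absolute
value at most one, and it vanishes unless each $y_s$ has at most $a$ conflicts.
In that event at most $qa\le10t^{11/30}\le\nu$ entries of $X$ lie outside
$\Gamma(Y)$. Looking only at the first $t$ entries, we see that the event has
probability at most $\binom t\nu\phi(Y)^{t-\nu}$.

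Each set underlies at most $q^q$ sequences. Lemma~\ref{lem:regular} and
\eqref{eq:regular-large} therefore give
\[
 \E\,S_D(X)^q\le 2(2qk\delta)^q+q^qt^\nu\exp(-t^{5/6}/2).
\]
The first term is at most $\rho^{(4-o(1))Dq}$ by \eqref{eq:absorb}. The second is
at most $\exp(-t^{5/6}/3)$, which is smaller than $\rho^{4Dq}$ because
$\kappa Dq\le t^{11/30+o(1)}$.
\end{proof}

\section{Proof of the one-step trading theorem}\label{sec:proof}

\subsection{Finding a set on which every trade is available}

\begin{proof}[Proof of Theorem~\ref{thm:one-step}]
We choose $Y_0$ and $X_0$ at random.

\medskip
\noindent\emph{1. The random choice.}
Let $W\subseteq P$ be nonempty. By (H4), the average density of a column on $W$ is
at least $(1-2/t)\rho$. Hence at least $\rho|R|/t$ columns have density at least
$(1-3/t)\rho$ on $W$. Select $2q$ columns in turn, each uniformly among the unused
columns that have density at least $(1-3/t)\rho$ on the common neighborhood of
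its predecessors. By (H2), every step has at least
$\rho|R|/t-2q\ge|R|/t^2$ options. Thus each possible sequence has probability at
most $(t^2/|R|)^{2q}$, and its underlying set $Y_0$ satisfies
\begin{equation}\label{eq:planted}
 \phi(Y_0)\ge((1-3/t)\rho)^{2q}\ge\rho^{2q}/2 .
\end{equation}
Next choose $\mathbf X=(x_1,\dots,x_{t+D_0})$ uniformly from
$\Gamma(Y_0)^{t+D_0}$. By \eqref{eq:pool}, $|\Gamma(Y_0)|\ge t^4$, so the entries of
$\mathbf X$ are distinct with probability $1-o(1)$.

\medskip
\noindent\emph{2. The change of measure.}
For $T\subseteq[t+D_0]$, let $\mathbf X_T$ be the corresponding subsequence. Let
$m=|T|$ and $\mathcal E\subseteq P^m$, and let $X\in P^m$ be uniformly random. Then
\[
 \Pr(\mathbf X_T\in\mathcal E\mid Y_0)
 =\phi(Y_0)^{-m}\Pr\nolimits_X\bigl(X\in\mathcal E\cap\Gamma(Y_0)^m\bigr).
\]
Since $(1-3/t)^m\ge1/t$, the first inequality in \eqref{eq:planted} gives
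$\phi(Y_0)^{-m}\le(t\rho^{-m})^{2q}$. A fixed $X$ lies in the common neighborhood
of $\cod(X)^{2q}$ sequences of $2q$ columns. Summing over the possible sequences,
we obtain
\begin{equation}\label{eq:change}
 \Pr(\mathbf X_T\in\mathcal E)\le
 \left(\frac{t^3}{|R|\rho^m}\right)^{2q}\E\bigl[\mathbf 1_{\mathcal E}(X)\cod(X)^{2q}\bigr].
\end{equation}

\medskip
\noindent\emph{3. Two unlikely events.}
First, \eqref{eq:change} immediately gives, for every $T$,
\begin{equation}\label{eq:bad1}
 \Pr\bigl(\cod(\mathbf X_T)\le t^{-4}|R|\rho^{|T|}\bigr)\le t^{-2q}.
\end{equation}
Second, suppose that $|T|=t+D$ with $D$ admissible. Let $\mathcal E$ be the set of
sequences $X$ with distinct entries and $|S_D(X)|>\rho^{3D/2}$. On $\mathcal E$ we
have $\cod(X)<k$ by (H1). By (H2) and \eqref{eq:absorb},
$t^3k/(|R|\rho^{t+D})\le\rho^{-(1+o(1))D}$. Since $q$ is even, Markov's inequality
and Lemma~\ref{lem:moment} bound $\Pr(X\in\mathcal E)$ by
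$\rho^{-3Dq/2}\rho^{(4-o(1))Dq}$. Hence \eqref{eq:change} gives
\begin{equation}\label{eq:bad2}
 \Pr(\mathbf X_T\in\mathcal E)\le\rho^{(-2-3/2+4-o(1))Dq}
 =\rho^{(1/2-o(1))Dq}\le t^{-2q}.
\end{equation}

At most $(2t)^q$ sets $T$ omit at most $q$ indices, and $D_0\le q$. By the union
bound, we may fix an outcome in which the entries of $\mathbf X$ are distinct and
\begin{align}
 \cod(\mathbf X_T)&>t^{-4}|R|\rho^{|T|}&&\text{whenever $T$ omits at most $q$ indices},
 \label{eq:good1}\\
 |S_D(\mathbf X_T)|&\le\rho^{3D/2}&&\text{whenever $|T|=t+D$ with $D$ admissible}.
 \label{eq:good2}
\end{align}
Let $X_0$ be the set of entries of $\mathbf X$.

\medskip
\noindent\emph{4. Counting columns with few conflicts.}
Let $D$ be admissible, and let $X=\mathbf X_T$ with $|T|=t+D$. Every outcome of
$X^-$ in \eqref{eq:probe} is a subsequence of $\mathbf X$ omitting
$D_0-D+4D\le q$ indices. By \eqref{eq:good1}, (H2) and \eqref{eq:absorb},
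\[
 \sum_{y\in R}\Pi[y,X]\ge t^{-4}|R|\rho^{t+D}\ge\rho^{(1+o(1))D}.
\]
Since $Q=\Pi-\Psi$, inequality \eqref{eq:good2} gives
\[
 \sum_{y\in R}Q[y,X]\ge\rho^{(1+o(1))D}-\rho^{3D/2}=\rho^{(1+o(1))D}.
\]
By \eqref{eq:pointwise} and Lemma~\ref{lem:poly}, each term on the left is at most
$\rho^{(4-o(1))D}$. So at least $\rho^{-(3-o(1))D}\ge k$ terms are nonzero. By
\eqref{eq:pointwise} and \eqref{eq:sizes}, each of the corresponding columns has at
most $\deg Q<3c\le73\kappa D/\log t$ conflicts with $X$.
\end{proof}

\subsection{Making $h$ trades}

\begin{corollary}\label{cor:none}
No graph satisfies \textup{(H1)--(H4)} when $t$ is sufficiently large.
\end{corollary}

\begin{proof}
Take $X_0,Y_0$ from Theorem~\ref{thm:one-step}. For $0\le i\le h$ we construct
$X_i\subseteq X_0$ and a set $Y_i$ of $2q+i$ columns such that
$X_i\subseteq\Gamma(Y_i)$ and
\begin{equation}\label{eq:excess}
 D_i:=|X_i|-t\ge\left(1-\frac{73\kappa}{\log t}\right)^iD_0 .
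\end{equation}
Recall that $\kappa=o(\log t)$ and $\kappa h\le2\sigma+\kappa$. For $i\le h$, the
right side of \eqref{eq:excess} is therefore at least
\[
 D_0\exp\!\left(-(73+o(1))\frac{2\sigma+\kappa}{\log t}\right)
 =t^{1/6-146/1000+o(1)}>t^{1/100}.
\]
So \eqref{eq:excess} implies that $D_i$ is admissible. If $i<h$, then $|Y_i|<k$, and
Theorem~\ref{thm:one-step} provides a column $y\notin Y_i$ with at most
$73\kappa D_i/\log t$ conflicts with $X_i$. Add $y$ to $Y_i$ and delete these
conflicts from $X_i$. This gives $X_{i+1}$ and $Y_{i+1}$. At the end, the $k$
columns of $Y_h$ have more than $t$ common neighbors, contrary to (H1).
\end{proof}

\subsection{Deducing the main results}\label{sec:deduction}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $G$ be a counterexample from the sequence in Section~\ref{sec:setup}. Random
subsets of the two classes have the same expected density as $G$, so we may pass
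to a subgraph and assume that $N=\lceil\rho^{-t}e^{-\sigma}\rceil$. Then
$N\le\rho^{-t}$ and $N=\exp(t^{1+o(1)})$.

Let $L$ be the set of rows of degree at least $(1-1/t)\rho N$. Since
$\rho N^2\le|L|N+(1-1/t)\rho N^2$, we have $|L|\ge\rho N/t$. Apply
Lemma~\ref{lem:average} to the graph between the columns and $L$, with $j=t-k$.
As $t/N\le\rho/t$, we obtain a set $Z$ of $t-k$ columns whose common neighborhood
$P$ in $L$ satisfies
\[
 |P|\ge\frac{\rho N}{t}\bigl((1-2/t)\rho\bigr)^{t-k}\ge t^{-2}e^{-\sigma}\rho^{-k}.
\]
Let $R$ consist of the columns outside $Z$, and let $H=G[P,R]$. We have just
verified (H3), and (H2) holds because $N/2\le|R|\le N$. Each row of $P$ has at
least $(1-1/t)\rho N-t\ge(1-2/t)\rho|R|$ neighbors in $R$, which is (H4). If $t$
rows of $P$ had $k$ common neighbors in $R$, then adding $Z$ would give a
$K_{t,t}$ in $G$. Hence (H1) holds too. This contradicts
Corollary~\ref{cor:none}.
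\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half} and Corollary~\ref{thm:ramsey}]
Theorem~\ref{thm:half} is the case $\rho=1/2$ of Theorem~\ref{thm:density}. In an
$r$-coloring of $K_{N,N}$, some color has density at least $\rho=1/r$. For
$2\le r\le t^\varepsilon/2$ we have $\rho(1-\rho)\ge1/(2r)\ge t^{-\varepsilon}$, so
Theorem~\ref{thm:density} applies to that color.
\end{proof}

\appendix
\section{Standard inequalities}

The first lemma is the counting argument of K\H{o}v\'ari, S\'os, and
Tur\'an~\cite{KST}.

\begin{lemma}\label{lem:average}
Suppose that a bipartite graph with classes $U,W$ has density at least $p$, and
let $1\le j\le p|U|$ be an integer. Then some $j$ vertices of $U$ have at least
$|W|(p-j/|U|)^j$ common neighbors.
\end{lemma}

\begin{proof}
A vertex of $W$ of degree $d$ is adjacent to all of a uniformly random
$j$-subset of $U$ with probability
\[
 \binom dj\Big/\binom{|U|}j\ge\left(\frac{\max\{d-j,0\}}{|U|}\right)^j .
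\]
The right side is a convex nondecreasing function of $d$. Sum over $W$ and apply
Jensen's inequality.
\end{proof}

\begin{lemma}\label{lem:collision}
Let $j_1,\dots,j_q$ be independent and uniform in $[\ell]$, where $q\le\ell$, and
let $A\subseteq[q]$. The probability that $A$ is exactly the set of indices whose
value occurs more than once is at most $(2\sqrt{q/\ell})^{|A|}$.
\end{lemma}

\begin{proof}
On this event, the indices that repeat an earlier value form a subset of $A$ of
size at least $|A|/2$. There are at most $2^{|A|}$ choices for that subset.
Whatever the earlier values are, a given index repeats one of them with
probability at most $q/\ell$.
\end{proof}

\end{document}
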